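\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Ic}{\mathcal I}
\newcommand{\ab}{\mathbf a}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{\sc Optimal Strichartz exponents for the fractional Schr\"odinger equation on compact manifolds without boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We first improve Dinh's Strichartz estimates for the Schr\"odinger equation of order $\sigma>1$ by a logarithm, on every compact manifold, for strictly admissible pairs with $2<p<\infty$. We then determine, in each dimension $d\geq2$ and for all $p,q\in[2,\infty]$, the best Sobolev exponent that is valid on all compact manifolds. In particular, the loss of $1/p$ derivatives found by Burq, G\'erard and Tzvetkov is optimal along the whole admissible line. Finally, for odd power nonlinearities, we show that the known threshold for local well-posedness cannot be lowered if the flow map is to be smooth.
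\end{abstract}

\section{Introduction and main results}
Let $(M,g)$ be a smooth compact Riemannian manifold of dimension $d$, without boundary. Set $P=-\Delta_g$ and $\Lambda_g=\sqrt P$. For $\sigma>1$ we study the equation
\[
i\partial_tu+\Lambda_g^\sigma u=0,\qquad u(0)=u_0,
\]
and the estimates
\begin{equation}\label{str}
\|e^{it\Lambda_g^\sigma}u_0\|_{L^p(I,L^q(M))}\leq C\|u_0\|_{H^s(M)}.
\end{equation}
Here and below $I$ is a bounded interval of positive length. We call $(p,q)$ \emph{admissible} if
\[
p\in[2,\infty],\qquad q\in[2,\infty),\qquad \frac2p+\frac dq\leq\frac d2 .
\]
For all $p,q\in[2,\infty]$ we put
\[
s_{pq}=\max\Big\{\frac d2-\frac dq-\frac1p,\ \frac d4-\frac d{2q}\Big\}.
\]
For admissible pairs the maximum is the first entry.

Burq, G\'erard and Tzvetkov \cite{BGT} proved (\ref{str}) for $\sigma=2$ on the line $2/p+d/q=d/2$, with $s=s_{pq}=1/p$. Dinh \cite[Theorem 1.2]{Dinh} obtained $s=s_{pq}$ for all $\sigma>1$ and all admissible pairs. Versions for orthonormal systems are given in \cite{WZZ,JXZ}. By H\"older's inequality in time and Sobolev embedding, (\ref{str}) holds for all $p,q\in[2,\infty]$ when $s>s_{pq}$.

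These bounds come from adding up estimates on time intervals of length $\lambda^{1-\sigma}$, where $\lambda$ is the frequency. Zonal harmonics on $\Sp^d$, $d\geq3$, show that this wastes nothing for admissible pairs with $p=2$. For $p>2$ and $\sigma=2$, the classical examples do better. For instance, when $d=2$ and $p=q=4$ we have $s_{pq}=1/4$, while $s>0$ suffices on flat tori \cite{BD} and $s>1/8$ suffices on the sphere \cite{BGT}. Huang and Sogge \cite{HSZoll} found the optimal exponents for $p=q$ on Zoll manifolds. In nonpositive curvature they gained a factor $(\log\lambda)^{-1/p}$ \cite{HS}, refining their work with Blair \cite{BHS}. As far as we know, it has remained open, for every admissible pair with $2<p<\infty$ and $d\geq2$, whether some exponent below $s_{pq}$ works on all compact manifolds.

Our first result gives the logarithmic gain off the line $2/p+d/q=d/2$, with no geometric assumption.

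\begin{theorem}\label{thm log}
Let $(M,g)$ be a smooth compact Riemannian manifold without boundary, $d\geq1$ and $\sigma>1$. If $2<p<\infty$, $2\le q<\infty$ and $2/p+d/q<d/2$, then
\[
\|e^{it\Lambda_g^\sigma}u_0\|_{L^p(I,L^q(M))}\leq C\big\|(\log(2+\Lambda_g))^{-1/p}u_0\big\|_{H^{s_{pq}}(M)}.
\]
\end{theorem}

Our main result is that no power can be gained, for any pair.

\begin{theorem}\label{thm opt}
Let $\sigma>1$ and let $M$ be any smooth compact manifold without boundary, of dimension $d\geq2$. There is a $C^\infty$ metric $g$ on $M$ such that (\ref{str}) fails for every $I$, all $p,q\in[2,\infty]$ and every $s<s_{pq}$. The same holds on $\R^d$ for a smooth metric which is Euclidean outside a compact set.
\end{theorem}

\begin{rem}
\begin{itemize}
\item[1.] Thus, for $d\geq2$, the infimum of the exponents $s$ for which (\ref{str}) holds on all compact manifolds is exactly $s_{pq}$. The exponent of \cite[Theorem 1.1]{Dinh} for bounded metrics on $\R^d$ is also optimal when $\sigma>1$.
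\item[2.] Theorem \ref{thm log} is false for $p=2$ on $\Sp^d$, $d\geq3$. We do not obtain a logarithmic gain on the line $2/p+d/q=d/2$, and we do not claim that the power of the logarithm is the best one.
\item[3.] The metric in Theorem \ref{thm opt} depends on $\sigma$, but not on $(p,q)$.
\end{itemize}
\end{rem}

To prove Theorem \ref{thm opt} we build about $\lambda^{1-\eps}$ concentrated quasimodes whose frequencies $\tau_n\sim\lambda$ satisfy $\tau_n^\sigma\in Q\Z$, with $Q\approx\lambda^{\sigma-1-\eps}$. A superposition of them returns to its initial state with period $2\pi/Q$, which is hardly longer than $\lambda^{1-\sigma}$. The quasimodes come from a one-dimensional potential with many barrier tops at the same height. We show that the function giving its quantization condition has a Taylor polynomial which can be adjusted freely. An expansion of $n$ in a large base then reduces the $\lambda^{1-\eps}$ conditions on the $\tau_n$ to a bounded number of equations.

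The analysis at a barrier top, and its use for concentration on hyperbolic geodesics, go back to Colin de Verdi\`ere and Parisse \cite{CP1,CP2}. We also use the method of comparison equations \cite{Olver} and an ansatz of Kravtsov--Ludwig type \cite{Ludwig}. The arrangement of the barriers is modelled on the Fabry--P\'erot cavities of optics.

As an application, consider
\[
i\partial_tu+\Lambda_g^\sigma u=-\mu|u|^{\nu-1}u,\qquad u(0)=u_0,\qquad\mu=\pm1,\tag{NLFS}
\]
with $\nu\geq3$ an odd integer and $d\geq2$. It is locally well-posed in $H^\gamma(M)$ for $\gamma>d/2-1/(\nu-1)$, see \cite{BGT,Dinh}.

\begin{coro}\label{coro}
Let $(M,g)$ be the compact manifold constructed in Theorem \ref{thm opt}, let $T>0$, and let $\gamma<d/2-1/(\nu-1)$. Then no $C^\nu$ map from a neighborhood of $0$ in $H^\gamma(M)$ to $H^\gamma(M)$ agrees with $u_0\mapsto u(T)$ on smooth solutions of \emph{(NLFS)}.
\end{coro}

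For $\sigma=2$, the threshold for a smooth flow of the cubic equation on a general surface is therefore $1/2$, compared with $1/4$ on $\Sp^2$ \cite{BGT2}. Also, the energy-critical quintic equation has no $C^5$ flow near $0$ in $H^1$ on some compact three-dimensional manifolds.

Section 2 contains the proof of Theorem \ref{thm log}. The one-dimensional quasimodes are built in Section 3 and are used in Section 4 to prove Theorem \ref{thm opt}. Section 5 treats the nonlinear equation.

\textbf{Notation.} We write $X\lesssim Y$ for $X\leq CY$, and $X\sim Y$ if also $Y\lesssim X$. A bound or a limit holds ``in $C^\infty$'' if it holds for each derivative, with constants depending on its order.

\section{Strichartz estimates with a logarithmic gain}
\subsection{Reduction of problem}
Let $U_h(t)=e^{ith^{-1}(h\Lambda_g)^\sigma}$ and let $\varphi\in C_0^\infty((0,\infty))$ be real. We use two results of \cite[Sections 2.1 and 3]{Dinh}. First, for admissible pairs and $0<h\leq1$,
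\begin{equation}\label{short}
\|U_h(t)\varphi(h^2P)u_0\|_{L^p([0,1],L^q)}\lesssim h^{-s_{pq}}\|u_0\|_{L^2}.
\end{equation}
Second, for a suitable $\varphi$ and $2\leq q<\infty$,
\begin{equation}\label{LP}
\|u\|_{L^q}\lesssim\|u\|_{L^2}+\Big(\sum_{k\geq1}\|\varphi(4^{-k}P)u\|_{L^q}^2\Big)^{1/2}.
\end{equation}

\begin{prop}
Suppose that for each $\varphi$ there is $c>0$ such that
\begin{equation}\label{disp}
\|U_h(t)\varphi^2(h^2P)\|_{L^1\to L^\infty}\lesssim h^{-d+c},\qquad1\leq|t|\leq c|\log h|.
\end{equation}
Then Theorem \ref{thm log} holds.
\end{prop}

\begin{proof}
Let $R_ju_0$ be the restriction of $U_h(t)\varphi(h^2P)u_0$ to $t\in[j,j+1]$. The assumptions on $(p,q)$ allow us to write $(1/p,1/q)=(1-\vartheta)(1/p_1,1/q_1)$ with $\vartheta>0$ and $(p_1,q_1)$ admissible. By (\ref{short}), the norm of $R_jR_k^*:L^{p'}L^{q'}\to L^pL^q$ is $O(h^{-2s_{pq}})$, and likewise for $(p_1,q_1)$. When $2\leq|j-k|\leq c|\log h|-1$, interpolation of the latter bound with (\ref{disp}) improves the former to $O(h^{-2s_{pq}+c\vartheta})$.

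Since $p'\leq p$ and $h^{c\vartheta}|\log h|^2$ is bounded, summing these blocks shows that (\ref{short}) holds on intervals of length $\sim|\log h|$. For small $h$, the interval $h^{1-\sigma}I$ is covered by $O(h^{1-\sigma}/|\log h|)$ of them. Rescaling time gives
\[
\|e^{it\Lambda_g^\sigma}\varphi(h^2P)u_0\|_{L^p(I,L^q)}\lesssim h^{-s_{pq}}|\log h|^{-1/p}\|u_0\|_{L^2}.
\]
Using a larger cutoff, we may replace $u_0$ by $\varphi(h^2P)u_0$ on the right. We conclude by (\ref{LP}), Minkowski's inequality and $s_{pq}>0$.
\end{proof}

\subsection{Dispersive estimates}
We now prove (\ref{disp}). The point is that different frequencies move along a geodesic at different speeds.

Let $k_x=\varphi(h^2P)\delta_x$. The kernel in (\ref{disp}) is $\langle U_h(t)k_x,k_y\rangle$. On $k_x$ we may replace $U_h(t)$ by $V(t)=e^{it\psi(h^2P)/h}$, where $\psi\in C_0^\infty((0,\infty))$ is real and $\psi(s)=s^{\sigma/2}$ near $\operatorname{supp}\varphi$. Compactly supported smooth functions of $h^2P$ are semi-classical pseudo-differential operators \cite[Proposition 2.1]{BGT}. In particular $|k_x(z)|\leq C_Nh^{-d}(1+\operatorname{dist}(x,z)/h)^{-N}$ for all $N$. By the composition formula \cite{Zworski}, there is an integer $l$ such that, for symbols $a$ supported in a fixed compact subset of $T^*M$,
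\begin{align}
\tfrac ih[\psi(h^2P),Op_h(a)]&=Op_h(\{\psi(|\xi|_g^2),a\})+O_{L^2\to L^2}(h\|a\|_{C^l}),\label{comm}\\
\langle Op_h(a)k_x,k_x\rangle&=(2\pi h)^{-d}\int_{T_x^*M}a(x,\xi)\varphi^2(|\xi|_g^2)\,d\xi+O(h^{1-d}\|a\|_{C^l}).\label{diag}
\end{align}
Let $\Phi_t$ be the Hamiltonian flow of $\psi(|\xi|_g^2)$. Then $\|a\circ\Phi_t\|_{C^l}\lesssim e^{C|t|}\|a\|_{C^l}$. Integrating (\ref{comm}) gives Egorov's theorem with an exponential constant, as in \cite{BR}:
\begin{equation}\label{egorov}
V(-t)Op_h(a)V(t)=Op_h(a\circ\Phi_{-t})+O_{L^2\to L^2}(he^{C|t|}\|a\|_{C^l}).
\end{equation}

Put $r=h^{1/(2l+2)}$. Let $\chi$ be a cutoff at scale $r$, equal to $1$ on $B(y,r)$ and supported in $B(y,2r)$. The decay of $k_y$ gives
\[
|\langle V(t)k_x,k_y\rangle|\lesssim h^{-d/2}\|\chi V(t)k_x\|_{L^2}+O(h^\infty).
\]
Apply (\ref{diag}) and (\ref{egorov}) to $a=\chi^2\tilde\varphi(|\xi|_g^2)$, with $\tilde\varphi=1$ on $\operatorname{supp}\varphi$. Since $Op_h(a)=\chi^2\tilde\varphi(h^2P)+O(hr^{-l})$, we get
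\[
h^d\|\chi V(t)k_x\|_{L^2}^2\lesssim\int_{T_xM}\chi^2\big(\exp_x(-\sigma t|\xi|^{\sigma-2}\xi)\big)\varphi^2(|\xi|^2)\,d\xi+he^{C|t|}r^{-l}.
\]
Short geodesic segments are minimizing, so a unit speed geodesic of length $O(|t|)$, $|t|\geq1$, spends time $O(|t|r)$ in $B(y,2r)$. Use polar coordinates and the arclength variable $\sigma|t||\xi|^{\sigma-1}$, whose derivative in $|\xi|$ is $\sim|t|$. This shows that the integral is $O(r)$. The last term is at most $r$ as long as $e^{C|t|}\leq h^{-1/2}$. The kernel is therefore $O(h^{-d}r^{1/2})$, which proves (\ref{disp}) and Theorem \ref{thm log}. \qed

\section{Quasimodes in one dimension}
\subsection{Notations}
Let $J\subset(1/4,1/2)$ be a compact interval. Take $K\geq1$, points $y_0<\dots<y_{K+1}$, and a compact neighborhood $J'$ of $[y_0,y_{K+1}]$ in the interior of $J$. The intervals $(y_j,y_{j+1})$ are called wells. Choose $W\in C^\infty(J)$, positive in the wells, such that
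\begin{itemize}
\item $W=y-y_0$ near $y_0$, and $W=y_{K+1}-y$ near $y_{K+1}$;
\item $W=(y-y_j)^2$ near $y_j$ for $1\leq j\leq K$;
\item $W=\sin^2y$ on a compact interval $J_0\subset(y_0,y_1)$ of positive length.
\end{itemize}
Let $A_j^*=\int_{y_j}^{y_{j+1}}\sqrt W$. In the $j$-th well, add to $\sqrt W$ the multiple $A_j-A_j^*$ of a bump function of integral one, supported away from $J_0$. For $A$ in a small closed ball $\mathcal A\subset\R^{K+1}$ centered at $A^*$, this gives a potential $W_A$ with the same properties and with $\int_{y_j}^{y_{j+1}}\sqrt{W_A}=A_j$. We call $(W_A)$ a \emph{chain} in $J$, and we set $S_j(y)=\int_{y_j}^y\sqrt{W_A}$.

Our parameters are $\varpi=(A,\delta,h,E)$. A function of $\varpi$, and possibly of $y$, is \emph{regular} if it is smooth for $\varpi\in\mathcal A\times[0,c]^2\times[-c,c]$, for some $c>0$. Its value \emph{at the origin} is its restriction to $\delta=h=E=0$. A \emph{perturbation} is a real regular function $U(y,\varpi)$, $y\in J$, which vanishes at the origin. We study
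\[
\mathcal L_\varpi=h^2\partial_y^2+W_A+hU .
\]
Finally, $T$ denotes the $\R$-linear map $Tz=\sqrt2\,z+\bar z$ of $\C$.

\subsection{The quantization condition}
The next lemma is a singular Bohr--Sommerfeld rule in the sense of \cite{CP2}. We prove it because we need the dependence on the parameters.

\begin{lem}\label{lem BS}
Fix a chain, a perturbation and $N\geq1$. There are real regular functions $c_0,\dots,c_K$ vanishing at the origin, and regular $\R$-linear maps $T_1,\dots,T_{K+1}$ equal at the origin to $T,\dots,T,\mathrm{Id}$, with the following property. For $h>0$ set
\begin{equation}\label{G}
\phi_j=\frac{A_j}h+c_j\log h,\qquad G=\re\big(T_{K+1}e^{i\phi_K}T_K\cdots e^{i\phi_1}T_1e^{i\phi_0}\big).
\end{equation}
Then there is a real $Y\in C^\infty(J)$, supported in $J'$, such that for all $l\geq0$
\begin{gather}
|(h\partial_y)^l\mathcal L_\varpi Y|\leq C_l(|G|+h^N),\label{Yeq}\\
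|(h\partial_y)^lY|\leq C_lh^{-1/4},\qquad\|Y\|_{L^2}+\|hY'\|_{L^2}\lesssim|\log h|.\label{Ybd}
\end{gather}
As $(\delta,h,E)\to0$ we have
\begin{equation}\label{Ywkb}
Y=W^{-1/4}\cos(S_0/h-\pi/4)+o(1)\quad\text{uniformly on }J_0 .
\end{equation}
If in addition $e^{i\phi_0}$ converges, then $h^{1/4}Y(y_1+h^{1/2}t)$ converges locally uniformly in $t$ to a nonzero function.
\end{lem}

\begin{proof}
\textbf{Step 1: Normal form.} We reduce to the case where $U$ equals a constant $\beta_j(\varpi)$ near each $y_j$, with $\beta_0=\beta_{K+1}=0$.

The substitution $Y=(\zeta')^{-1/2}Z\circ\zeta$ replaces the potential by $(\zeta')^{-2}(W_A+hU-\frac{h^2}2\{\zeta,y\})$, where $\{\zeta,y\}$ is the Schwarzian derivative. Near $y_j$, translated to $0$, we want this to equal $W(\zeta)+h\beta_j+O(h^{N+2})$. Put $\zeta=y+\sum_{l=1}^{N+1}h^l\zeta_l$ and $\beta_j=\sum_{l=1}^{N+1}h^{l-1}\beta_{jl}$. We obtain
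\[
2W\zeta_l'+W'\zeta_l+\beta_{jl}=F_l,
\]
where $F_1=U$ and $F_l$ is determined by the previous terms. Regular solutions are
\[
\beta_{jl}=F_l(0),\quad\zeta_l=\frac1{2y}\int_0^y\frac{F_l(t)-F_l(0)}t\,dt\qquad\text{if }W=y^2,
\]
and $\beta_{jl}=0$, $\zeta_l=\pm\int_0^1F_l(t^2y)\,dt$ if $W=\pm y$.

Cutting off the $\zeta_l$ near the $y_j$ gives a diffeomorphism $\zeta=y+O(h)$ of $J$, which is the identity on $J_0$ and outside $J'$. The new potential is $W_A+h\tilde U$. Here $\tilde U$ is again a perturbation, because $\zeta_1$ is linear in $U$. By (\ref{Ybd}) the remainder $O(h^{N+2})$ may be dropped. All assertions of the lemma are preserved by the substitution.

\textbf{Step 2: Solutions near the zeros.} For $1\leq j\leq K$ and $t=h^{-1/2}(y-y_j)$, the equation becomes Weber's equation $Z''+(t^2+\beta)Z=0$ with $\beta=\beta_j$. On $t>0$ it has the solution
\[
Z_+(t)=t^{-1/2+i\beta/2}e^{it^2/2}m(t^{-2},\beta),\qquad m(s,\beta)=\frac1{\Gamma(a)}\int_0^\infty e^{-v}v^{a-1}(1+ivs)^{-a-1/2}\,dv,
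\]
where $a=(1-i\beta)/4$. This is the Laplace integral for the confluent hypergeometric function \cite{Olver}. The function $m$ is smooth up to $s=0$, and $m(0,\beta)=1$.

Every real solution equals $\re(z^+e^{-i\pi/4}Z_+(t))$ for $t>0$ and $\re(z^-e^{-i\pi/4}\overline{Z_+(-t)})$ for $t<0$. The $\R$-linear map $z^-\mapsto z^+$ is smooth in $\beta$. For $\beta=0$, the even and odd solutions are given on $t>0$ by $\sqrt t\,J_{\mp1/4}(t^2/2)$. The asymptotics of these Bessel functions show that $e^{\pm3i\pi/8}\mapsto e^{\pm i\pi/8}$. Hence the map is $T$ when $\beta=0$.

The local solution $Y=h^{-1/4}Z(t)$ thus has, on the right and on the left of $y_j$, the form
\begin{equation}\label{local}
\re\big(z_j^\pm h^{\mp i\beta_j/4}e^{i(S_j/h-\pi/4)}m_j^\pm(y,\varpi)\big).
\end{equation}
Here $m_j^\pm$ is regular for $y\neq y_j$ and equals $W^{-1/4}$ at the origin.

Near $y_0$ we take $Y=\sqrt\pi\,h^{-1/6}\mathrm{Ai}(-h^{-2/3}(y-y_0))$. By the corresponding integral for the Airy function, it has the form (\ref{local}) on the right of $y_0$, with $z_0^+=1$. By reflection, the solutions which decay to the right of $y_{K+1}$ are those with $z_{K+1}^-\in i\R$.

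\textbf{Step 3: Matching.} The amplitudes $m_j^\pm$ solve
\[
2i\sqrt{W_A}\,m'+i(\sqrt{W_A})'m+Um+hm''=0 .
\]
On a large compact part of the $j$-th well, the WKB recursion gives a regular solution $m_j$ modulo $O(h^N)$, equal to $W_A^{-1/4}$ at the origin.

Consider an interval on which both $m_j$ and $m_j^+$ are defined. Subtract from $m_j^+$ the multiple of $m_j$ which has the same value at a chosen point. If the difference is $O(h^l)$ in $C^\infty$ and $l<N$, then the equation, read as a first order equation with source $-hm''$, shows that it is $O(h^{l+1})$. So it is $O(h^N)$. The same applies to $m_{j+1}^-$. Consequently the local solutions at $y_j$ and $y_{j+1}$ match a common WKB solution, up to $O(h^N)$, provided that
\[
z_{j+1}^-=\gamma_j\,h^{-i(\beta_j+\beta_{j+1})/4}e^{iA_j/h}z_j^+,
\]
where $\gamma_j$ is regular and equals $1$ at the origin.

Define all $z_j^\pm$ in this way, starting from $z_0^+=1$. Then $\re z_{K+1}^-$ has the form (\ref{G}), with $c_j=-(\beta_j+\beta_{j+1})/4$. Near $y_{K+1}$ use the decaying solution with coefficient $i\im z_{K+1}^-$, which creates a mismatch $O(|G|)$. Glue with a fixed partition of unity and cut off the exponentially small Airy tails. This gives (\ref{Yeq}).

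The other assertions follow from the explicit local solutions. For (\ref{Ybd}), use $|Z^{(l)}(t)|\lesssim\langle t\rangle^{l-1/2}$ and $|\mathrm{Ai}^{(l)}(t)|\lesssim\langle t\rangle^{l/2-1/4}$.
\end{proof}

\subsection{Choice of the phases}
Let $G_0(\phi)=\re(e^{i\phi_K}T\cdots e^{i\phi_1}Te^{i\phi_0})$.

\begin{lem}\label{lem jet}
Given $m,k\geq1$, there are $K\geq1$, $\phi^*\in\R^{K+1}$ and an integer $(K+1)\times m$ matrix $\mathsf L$ with the following property. Consider the map which sends $a\in\R^{K+1}$ to the Taylor polynomial of order $k$, at $x=0$, of
\[
\R^m\ni x\mapsto G_0(\phi^*+a+2\pi\mathsf Lx).
\]
This map vanishes at $a=0$, and its differential there is onto the real polynomials of degree at most $k$.
\end{lem}

\begin{proof}
Consider the $\R$-linear maps
\[
\mathsf F(\alpha,\psi)=e^{-i(\psi+\pi/2)}\,T\,e^{i(\alpha+\pi/2)}\,T\,e^{i\psi}.
\]
Since $T(iTz)=iz$ and $T^2z=3z+2\sqrt2\,\bar z$, we have
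\[
\mathsf F(0,\psi)=\mathrm{Id},\qquad\partial_\alpha\mathsf F(0,\psi)1=i(3+2\sqrt2\,e^{-2i\psi}).
\]
Let $\psi_1(x),\dots,\psi_R(x)$ list the functions $2\pi\ell\cdot x$ and $2\pi\ell\cdot x-\pi/4$ for $\ell\in\{0,\dots,k\}^m$. The expression
\[
\re\big(e^{i(\alpha_0-\pi/2)}\mathsf F(\alpha_R,\psi_R(x))\cdots\mathsf F(\alpha_1,\psi_1(x))1\big)
\]
has the form $G_0(\phi^*+a+2\pi\mathsf Lx)$, with $K=2R$ and $a$ linear in $\alpha$. It vanishes identically in $x$ when $\alpha=0$. Its derivatives in $\alpha$ there are $1$ and the functions $3+2\sqrt2\cos2\psi_j(x)$.

The span of these derivatives contains the real and imaginary parts of $\prod_j(e^{4\pi ix_j}-1)^{\ell_j}$ for $|\ell|\leq k$. This product equals $(4\pi i)^{|\ell|}x^\ell$ plus terms of higher degree, which proves surjectivity.
\end{proof}

\subsection{Choice of the frequencies}
Fix an integer $D\geq2$ and $\lambda_0\in[0,1]$. For a large integer $B$ set
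\[
m=D^2-1,\qquad\lambda=B^{D(D+1)}+\lambda_0,\qquad\delta=B^{-1/2},\qquad Q=\lambda^{\sigma-1}B^{-D-3},
\]
and
\[
\Nc=\Big\{n=\sum_{l=1}^mn_lB^{l-1}:\ n_l\in\Z,\ 0\leq n_l\leq B^{1-1/D}\Big\}.
\]
Let $\Nc'\subset\Nc$ be defined by $n_l=0$ for $l\geq D(D+1)/2$. Counting digits gives
\begin{equation}\label{count}
|\Nc|\gtrsim\lambda^{1-2/D},\quad|\Nc'|\gtrsim\lambda^{1/2-1/D},\quad\max_{n\in\Nc'}Bn=o(\lambda^{1/2}),\quad Q\gtrsim\lambda^{\sigma-1-2/D}.
\end{equation}
Limits are taken as $B\to\infty$. They are uniform in $n$, and the constants do not depend on $B$ or $n$.

\begin{prop}\label{prop tune}
Given $D$, $N$ and $J$, there is a chain in $J$ with the following property. For every perturbation $U$, every $\lambda_0$ and all large $B$, there are $A\in\mathcal A$ and numbers $|E_n|\leq\delta$, $n\in\Nc$, such that
\[
\tau_n:=\lambda+Bn+\delta E_n\quad\text{satisfies}\quad\tau_n^\sigma\in Q\Z .
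\]
Moreover, with $h=h_n=(\delta\tau_n)^{-1}$ and $\varpi=(A,\delta,h_n,E_n)$, there are real smooth functions $Y_n$, supported in $J'$, which satisfy (\ref{Ybd}), (\ref{Ywkb}) and
\[
|(h\partial_y)^l\mathcal L_\varpi Y_n|\leq C_l\lambda^{-N}\quad\text{for all }l.
\]
Also $Y_n\gtrsim(\delta\lambda)^{1/4}$ on an interval of length $\lambda^{-1/2}$ which is independent of $n$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem jet} with $k=D^2(D+1)N$, and take any chain with the resulting $K$. Given $U$, apply Lemma \ref{lem BS} with $2N$ in place of $N$. Note that $h_n^{2N}\leq\lambda^{-N}$ for large $B$.

\textbf{Step 1: The frequencies.} For $n\in\Nc$ define $x=x(n)\in\R^m$ by $x_l=\sum_{j\leq l}n_jB^{j-1-l}$, and put $x_0=0$. Then
\begin{equation}\label{digits}
|x|\lesssim B^{-1/D},\qquad x_l\equiv nB^{-l}\pmod1,\qquad n_l=Bx_l-x_{l-1},\qquad n=B^mx_m .
\end{equation}
Take the Taylor polynomial of order $D+1$ of $(\lambda+\xi)^\sigma$ at $\xi=0$, and substitute $\xi=\sum_ln_lB^l$. Write the resulting polynomial in $n_1,\dots,n_m$ as $\Theta_0+\Theta_1$. Here both parts have degree at most $D+1$, the coefficients of $\Theta_0$ lie in $Q\Z$, and those of $\Theta_1$ lie in $[0,Q)$.

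By means of $n_l=Bx_l-x_{l-1}$, regard $\Theta_0$ and $\Theta_1$ as functions on the unit ball of $\R^m$. Since $B^{m+1}/\lambda\leq B^{-D}$, we have in $C^\infty$
\[
\Theta_0-(\lambda+B^{m+1}x_m)^\sigma=O\big(\lambda^\sigma B^{-D(D+2)}+QB^{D+1}\big)=O(\lambda^{\sigma-1}B^{-2}).
\]
Hence
\[
\tau(x):=\Theta_0^{1/\sigma}=\lambda+B^{m+1}x_m+\delta E(x),\qquad E=O(B^{-3/2})\text{ in }C^\infty .
\]
Set $E_n=E(x(n))$. The digits are integers, so $\tau_n^\sigma\in Q\Z$.

\textbf{Step 2: The actions.} Choose $A^1=A^*+O(\delta)$, and then $a^1\in[0,2\pi)^{K+1}$, so that
\[
\delta BA^1\equiv2\pi\mathsf L(B^{-1},\dots,B^{-m})^t,\qquad\delta\lambda A^1+a^1\equiv\phi^*\pmod{2\pi}.
\]
For $|a|\leq1$ put $A(a)=A^1+(a^1+a)/(\delta\lambda)$, which lies in $\mathcal A$ for large $B$. Put also $h(x)=(\delta\tau(x))^{-1}$ and $\varpi(x,a)=(A(a),\delta,h(x),E(x))$.

By (\ref{digits}), at $x=x(n)$ the vector of phases in (\ref{G}) is congruent modulo $2\pi$ to $\phi^*+a+2\pi\mathsf Lx+\mathsf r(x,a)$, where
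\[
\mathsf r(x,a)=(a^1+a)\frac{B^{m+1}x_m}\lambda+\delta^2E(x)A(a)+c(\varpi(x,a))\log h(x)
\]
and $c=(c_0,\dots,c_K)$. In $C^\infty$ with respect to $(x,a)$, the last three components of $\varpi$ are $O(\delta)$, the first is bounded, and $\log h=O(\log B)$. As $c$ vanishes at the origin, $\mathsf r\to0$ in $C^\infty$.

For all $x$ in the unit ball, let $G_B(x,a)$ be the expression (\ref{G}) with the maps $T_j(\varpi(x,a))$ and the phases $\phi^*+a+2\pi\mathsf Lx+\mathsf r(x,a)$. Then
\[
G_B(x,a)\to G_0(\phi^*+a+2\pi\mathsf Lx)\quad\text{in }C^\infty .
\]
A zero of a submersion persists under small $C^1$ perturbations. So Lemma \ref{lem jet} gives $a_B\to0$ such that $G_B(\cdot,a_B)$ has zero Taylor polynomial of order $k$ at $0$. Take $A=A(a_B)$. For every $n\in\Nc$, the quantity (\ref{G}) then satisfies
\[
|G|=|G_B(x(n),a_B)|\lesssim B^{-k/D}\lesssim\lambda^{-N}.
\]
Lemma \ref{lem BS} provides $Y_n$. Finally $e^{i\phi_0}\to e^{i\phi_0^*}$ and $\delta\lambda h_n\to1$ uniformly in $n$. The last assertion of Lemma \ref{lem BS} therefore gives the lower bound, after a common change of sign. This sign plays no role in our use of (\ref{Ywkb}), which is to be read up to that sign.
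\end{proof}

\section{Optimality of the Strichartz exponents}
\subsection{Reduction of problem}
Let $\eps=1/D$ and $N_0=\sigma+d+2$. A \emph{resonant family} of order $D$ on a complete manifold $(M,g)$ consists of the following data:
\begin{itemize}
\item numbers $\lambda\geq D$ and $Q\in[\lambda^{\sigma-1-3\eps},\lambda^{\sigma-1}]$;
\item a $1$-separated set of numbers $\tau_n\in[\lambda/2,2\lambda]$, $n\in\Sc$, with $\tau_n^\sigma\in Q\Z$;
\item compactly supported $e_n\in H^2(M)$ with $\|e_n\|_{L^2}\leq\lambda^\eps$ and $\|(P-\tau_n^2)e_n\|_{L^2}\leq\lambda^{-2N_0}$.
\end{itemize}
It is of \emph{point type} if $|\Sc|\geq\lambda^{1-3\eps}$ and there is a function $\psi$ such that
\[
\|\psi\|_{L^{q'}}\leq\lambda^{d/q}\quad(2\leq q\leq\infty),\qquad|\langle e_n,\psi\rangle|\geq\lambda^{(d-1)/2-\eps}\quad(n\in\Sc).
\]
It is of \emph{packet type} if $|\Sc|\geq\lambda^{1/2-2\eps}$ and, for each $0\leq t\leq\lambda^{1-\sigma}$,
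\[
\Big|\sum_{n\in\Sc}e^{it\tau_n^\sigma}e_n\Big|\geq|\Sc|\lambda^{(d-1)/4-\eps}\quad\text{on a set of measure at least }\lambda^{-d/2-\eps}.
\]

\begin{prop}\label{prop red}
Suppose that $(M,g)$ has resonant families of both types for all large $D$. Let $p,q\in[2,\infty]$. Then for all large $D$ there are $\lambda\geq D$ and $u_0\neq0$, with $\Lambda_g$-spectrum in $[\lambda/4,4\lambda]$, such that
\begin{equation}\label{lower}
\|e^{it\Lambda_g^\sigma}u_0\|_{L^p(I,L^q)}\geq c\,\lambda^{s_{pq}-5/D}\|u_0\|_{L^2},
\end{equation}
where $c>0$ is independent of $D$. In particular (\ref{str}) fails for $s<s_{pq}$.
\end{prop}

\begin{proof}
Let $\tilde e_n$ be the spectral projection of $e_n$ to $|\Lambda_g-\tau_n|\leq\lambda^{-N_0}$. The $\tilde e_n$ are orthogonal, and $\|e_n-\tilde e_n\|_{L^2}\leq\lambda^{-N_0}$. Given $|a_n|=1$, set $u_0=\sum a_n\tilde e_n$ and $\Sigma(t)=\sum a_ne^{it\tau_n^\sigma}e_n$. Since $|\Sc|\leq2\lambda$, the spectral theorem gives
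\[
\|u_0\|_{L^2}\leq\lambda^\eps|\Sc|^{1/2},\qquad\|e^{it\Lambda_g^\sigma}u_0-\Sigma(t)\|_{L^2}\lesssim\lambda^{-d}\quad(t\in I).
\]
The function $\Sigma$ has period $2\pi/Q$, and $Q\to\infty$ as $D\to\infty$.

For a family of point type, choose $a_n$ with $a_n\langle e_n,\psi\rangle>0$. For $t\in I$ lying in $\frac{2\pi}Q\Z+[0,(2\lambda)^{-\sigma}]$, pairing with $\psi$ gives
\[
\|e^{it\Lambda_g^\sigma}u_0\|_{L^q}\gtrsim|\Sc|\lambda^{(d-1)/2-d/q-\eps}.
\]
These times have measure $\gtrsim Q\lambda^{-\sigma}\geq\lambda^{-1-3\eps}$. We obtain the exponent $d/2-d/q-1/p-5\eps$ in (\ref{lower}).

For a family of packet type, take $a_n=1$. By Chebyshev's inequality, $|e^{it\Lambda_g^\sigma}u_0-\Sigma(t)|\leq1$ outside a set of measure $O(\lambda^{-2d})$. Hence, for $t\in I$ lying in $\frac{2\pi}Q\Z+[0,\lambda^{1-\sigma}]$,
\[
\|e^{it\Lambda_g^\sigma}u_0\|_{L^q}\gtrsim|\Sc|\lambda^{(d-1)/4-d/(2q)-3\eps/2}.
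\]
These times have measure $\gtrsim\lambda^{-3\eps}$. We obtain the exponent $d/4-d/(2q)-5\eps$.
\end{proof}

It remains to construct the families. Fix an integer $N\geq2N_0+5$. For a given interval $J$ we use the chain of Proposition \ref{prop tune}, and a cutoff $\chi_J$ which is supported in the interior of $J$ and equals $1$ near $J'$. In Subsections 4.2 and 4.3, constants may depend on $D$ and $J$. They are absorbed in the powers $\lambda^\eps$ by taking $B$ large.

Our metrics are conformal perturbations $g=(1+\rho)g_0$. With $R=(1+\rho)^{(d-2)/4}$ and $V_\rho=-R^{-1}\Delta_{g_0}R$, we have
\begin{equation}\label{conf}
(\Delta_g+\tau^2)u=(1+\rho)^{-1}R^{-1}\big(\Delta_{g_0}+\tau^2(1+\rho)+V_\rho\big)(Ru).
\end{equation}

\subsection{Families of packet type}
\begin{prop}\label{prop packet}
Fix $D$ and $J$, and let $g_0=dy^2+d\omega^2$ on $[0,1]\times\Sp^{d-1}$. There are functions $\rho(y)$, supported in $J$ and arbitrarily small in $C^\infty$, such that $(1+\rho)g_0$ has a resonant family of order $D$ and of packet type, supported in $J\times\Sp^{d-1}$.
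\end{prop}

\begin{proof}
Take $\rho=\delta^2\chi_JW_A$, which tends to $0$ in $C^\infty$. Choose $\lambda_0$ so that $k_n=\lambda+Bn-(d-2)/2$ is an integer. Apply Proposition \ref{prop tune} to the perturbation
\[
U=2E+h\big((d-2)^2/4-\delta^2E^2+V_\rho\big).
\]
For $n\in\Sc=\Nc'$ put $e_n=R^{-1}Y_n(y)k_n^{(d-2)/4}(\omega_1+i\omega_2)^{k_n}$. The definition of $U$ gives
\[
h_n^2\big(\partial_y^2-k_n(k_n+d-2)+\tau_n^2(1+\rho)+V_\rho\big)=\mathcal L_\varpi .
\]
By (\ref{conf}), (\ref{Ybd}) and (\ref{count}), this is a resonant family.

Let $\vartheta=\arg(\omega_1+i\omega_2)$. For $0\leq t\leq\lambda^{1-\sigma}$, the bound $Bn=o(\lambda^{1/2})$ gives
\[
t\tau_n^\sigma+k_n\vartheta=t\lambda^\sigma+k_0\vartheta+Bn(\vartheta+\sigma\lambda^{\sigma-1}t)+o(1).
\]
Consider the set where $|\vartheta+\sigma\lambda^{\sigma-1}t|\leq\lambda^{-1/2}$, $|(\omega_3,\dots,\omega_d)|\leq\lambda^{-1/2}$, and $y$ lies in the interval given by Proposition \ref{prop tune}. It has measure $\sim\lambda^{-d/2}$. On it, the terms $e^{it\tau_n^\sigma}e_n$ have the same argument up to $o(1)$, and modulus $\gtrsim\delta^{1/4}\lambda^{(d-1)/4}$. So the family is of packet type.
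\end{proof}

\subsection{Families of point type}
Let $L=4\pi$. Consider on the sphere a smooth metric $g_0=dr^2+b(r)^2d\omega^2$, with $0\leq r\leq2L$ and $\omega\in\Sp^{d-1}$, such that
\begin{equation}\label{b}
b(r)=r\text{ on }[0,3],\qquad b=1\text{ on }[4,6],\qquad b(2L-r)=b(r).
\end{equation}
Then $\kappa:=\int_1^Lb^{-2}dr-1$ is positive. Fix a real $\chi\in C_0^\infty((4,5))$ with $\int\chi=\kappa$. From now on $y\in[0,\pi]$ is the angle between $\omega$ and a fixed $\omega_*\in\Sp^{d-1}$. A function of $y$ supported in $J$ is extended to an even function of $\omega$.

\begin{prop}\label{prop point}
Fix $D$ and $J$. There are functions $\rho$, arbitrarily small in $C^\infty$, such that $(1+\rho)g_0$ has a resonant family of order $D$ and of point type. The function $\rho$ is invariant under $r\mapsto2L-r$ and $\omega\mapsto-\omega$. Up to these symmetries, $\rho$ is supported in $\{4<r<5,\ y\in J\}$, and the $e_n$ are supported in $\{r\leq2\}\cup\{y\in J\}$.
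\end{prop}

\begin{proof}
We take $\rho=\delta^2\chi(r)\chi_J(y)f(y,A,\delta)$ for $r\leq L$, with $f$ to be found. The cutoff $\chi_J$ will equal $1$ on the support of our functions, so we omit it from the computation. By (\ref{conf}), the equation $(\Delta_g+\tau^2)u=0$ for $u=R^{-1}b^{-(d-1)/2}v$ reads
\[
\mathcal Pv:=\big(\tilde\Delta+\tau^2(1+\rho)+V\big)v=0,\qquad\tilde\Delta=\partial_r^2+b^{-2}\Delta_\omega .
\]
Here $V$ is real and smooth in $(r,y,A,\delta)$, and $V=-(d-1)(d-3)/(4r^2)$ for $r\leq3$. We write $\nabla F_1\cdot\nabla F_2=\partial_rF_1\partial_rF_2+b^{-2}\partial_yF_1\partial_yF_2$.

\textbf{Step 1: The ansatz.} Let $\tau=(\delta h)^{-1}$. The equation $\mathcal L_\varpi Y=0$ means that $\mathbf Y=(Y,hY')^t$ solves
\[
h\mathbf Y'=\Mc\mathbf Y,\qquad\Mc=\begin{pmatrix}0&1\\-W_A-hU&0\end{pmatrix}.
\]
On $1\leq r\leq L$ we look for a solution
\[
w=e^{i\tau r}e^{i\delta\theta/h}\,\ab\,\mathbf Y(\zeta),
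\]
where $\theta(r,y)$ and $\zeta(r,y)$ are real and $\ab(r,y)$ is a complex row vector. We have
\[
\delta h^2e^{-i\tau r}\mathcal Pe^{i\tau r}=2ih\partial_r+\delta(h^2\tilde\Delta+\chi f+h^2V),\qquad\Mc^2=-(W_A+hU)\,\mathrm{Id}.
\]
It follows that $\mathcal Pw=0$ if
\begin{gather}
2\partial_r\theta=\chi f-W_A(\zeta)|\nabla\zeta|^2-\delta^2|\nabla\theta|^2,\qquad\partial_r\zeta=-\delta^2\nabla\theta\cdot\nabla\zeta,\label{eik}\\
2i\partial_r\ab+\delta\,\mathcal T\ab=0.\label{tra}
\end{gather}
Here, with $\Mc$, $\Mc'$ and $U$ evaluated at $\zeta$,
\[
\mathcal T\ab=(2\nabla\zeta\cdot\nabla\ab+\ab\tilde\Delta\zeta)\Mc+|\nabla\zeta|^2\ab(\Mc'-U)+h(\tilde\Delta+V)\ab+i\delta(2\nabla\theta\cdot\nabla\ab+\ab\tilde\Delta\theta).
\]

\textbf{Step 2: Phases and amplitudes.} We solve these equations in formal power series in $\delta$, with $A,h,E$ as independent parameters. The functions $f$ and $U$ are among the unknowns. A subscript $j$ denotes the coefficient of $\delta^j$.

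Let $\mathcal C$ be the algebra of smooth functions of $(r,y)\in[1,L]\times J$ and of the parameters which are polynomials in $1/r$ for $r\leq3$. We write $F(\infty)$ for the constant term of this polynomial. If the polynomial of $F$ is divisible by $r^{-2}$, there is a unique $\Ic F\in\mathcal C$ with $\partial_r\Ic F=F$ and $(\Ic F)(\infty)=0$. This divisibility holds for every term on the right of (\ref{eik}) and in $\mathcal T\ab$. Note that
\[
(\Ic b^{-2})(L)=(\Ic\chi)(L)=\kappa .
\]
With $\alpha(y)$ real and unknown, we impose
\begin{equation}\label{bc}
\theta(\infty)=0,\quad\zeta(\infty)=y,\quad\ab(\infty)=(\alpha,0),\qquad\theta(L)=0,\quad\im\big(e^{iL\delta E}\ab(L)\big)=0 .
\end{equation}

In (\ref{eik}) we get $\zeta_0=y$, and each $\zeta_j$ is determined by earlier coefficients. Next, $2\theta_j$ equals $f_j\Ic\chi$ plus known terms, so the condition $\theta_j(L)=0$ determines $f_j$. In particular $f_0=W_A$. The series $f,\theta,\zeta$ are real and \emph{do not depend on $h$ or $E$}.

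In (\ref{tra}) we get $\ab_0=(\alpha_0,0)$ and $\ab_{j+1}=(\alpha_{j+1},0)+\frac i2\Ic(\mathcal T\ab)_j$. For a function $\alpha$ of $y$, the leading part of $\mathcal T$ is
\[
\mathcal T_0(\alpha,0)=\Big(-b^{-2}U_0\alpha+h(b^{-2}\Delta_\omega+V_0)\alpha,\ \ b^{-2}\big(2\alpha'+(d-2)\alpha\cot y\big)\Big).
\]
At order $\delta$, the last condition in (\ref{bc}) is $\frac12\Ic\mathcal T_0(\alpha_0,0)(L)+LE(\alpha_0,0)=0$. It is solved by
\[
\alpha_0=(\sin y)^{-(d-2)/2},\qquad U_0=\frac{2LE}\kappa+h\Big(\frac{\Delta_\omega\alpha_0}{\alpha_0}+\frac{(\Ic V_0)(L)}\kappa\Big).
\]
At order $\delta^{j+1}$, $j\geq1$, the real function $\alpha_{j+1}$ does not appear, and the condition is
\[
\tfrac12\Ic\mathcal T_0(\alpha_j,0)(L)+LE(\alpha_j,0)-\tfrac\kappa2(\alpha_0U_j,0)=\text{a known real vector}.
\]
The second component is a first order linear equation for $\alpha_j$. We solve it with zero value at the left end of $J$. The first component then gives $U_j$.

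Truncate all series at a fixed order $N_1>2D(D+1)N$. Then $U$ is a perturbation, since $U_0=0$ when $h=E=0$. Apply Proposition \ref{prop tune} to it, with $\lambda_0$ chosen so that $\lambda L\equiv(d+1)\pi/4\pmod\pi$. This fixes $A$, and hence one function $\rho$ for all $n$. It tends to $0$ in $C^\infty$.

For $n\in\Sc=\Nc$, take $(\tau,h,E,Y)=(\tau_n,h_n,E_n,Y_n)$ and put
\[
v=\re\big(e^{-i(d-1)\pi/4}w\big).
\]
Since $\zeta=y+O(\delta^2)$, this function is supported where $\chi_J=1$. By (\ref{Ybd}),
\[
\|v\|_{L^2}\lesssim\log\lambda,\qquad\mathcal Pv=O(\lambda^{3-N})\quad\text{on }1\leq r\leq L.
\]

\textbf{Step 3: The equator.} We have $\tau L-(d-1)\pi/4\equiv\pi/2+L\delta E\pmod\pi$. So (\ref{bc}) gives $v(L,\cdot)=O(\lambda^{1-N})$, and each derivative costs at most a factor $\lambda$. Subtract from $v$ the product of $v(L,\cdot)$ and a cutoff in $r$ near $L$. Then extend $v$ oddly across $r=L$. The result is $H^2$ across $r=L$ and satisfies the same bounds.

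\textbf{Step 4: The poles.} Identify $\{r\leq3\}$ with a ball in $\R^d$. Use the polynomials in $1/r$ to continue $v$ from $1\leq r\leq3$ to a function $v^\flat$ on the Euclidean region $r\geq1$. It satisfies
\[
(\partial_r^2+\Omega(r))v^\flat=O(\lambda^{3-N}r^{-2}),\qquad\Omega(r)=\tau^2+r^{-2}\big(\Delta_\omega-(d-1)(d-3)/4\big),
\]
because every error term in Steps 1 and 2 contains the factor $r^{-2}$.

Let $F=\alpha Y$, a real even function on $\Sp^{d-1}$. Let $\Pi$ be the spectral projection to $-\Delta_\omega\leq\tau^2/4$. An angular derivative costs only a factor $h^{-1}=\delta\tau$, and $\delta$ is comparable to a fixed negative power of $\lambda$. Therefore $1-\Pi$ applied to $F$, $v^\flat$ or $\partial_rv^\flat$ is $O(\lambda^{-\infty})$ in $L^2(\Sp^{d-1})$. Set
\[
H(x)=\frac12\Big(\frac\tau{2\pi}\Big)^{(d-1)/2}\int_{\Sp^{d-1}}e^{i\tau x\cdot\omega}\,\Pi F(\omega)\,d\omega .
\]
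Then $(\Delta+\tau^2)H=0$. Plancherel's theorem on hyperplanes, applied to finitely many caps, gives $\|H\|_{L^2(|x|\leq2)}\lesssim\|F\|_{L^2}\lesssim\log\lambda$.

By stationary phase and (\ref{bc}), both $r^{(d-1)/2}H$ and $\Pi v^\flat$ are asymptotic to $\Pi F\cos(\tau r-(d-1)\pi/4)$ as $r\to\infty$, and the same holds after one derivative in $r$. Let $z$ be their difference, and let $\mathcal E(r)=\|\partial_rz\|^2+\langle\Omega z,z\rangle$, with norms in $L^2(\Sp^{d-1})$. On the range of $\Pi$ we have $\Omega\geq\tau^2/2$ and $\|\Omega'\|\lesssim\tau^2r^{-3}$. Hence
\[
\mathcal E(\infty)=0,\qquad|\mathcal E'|\lesssim r^{-2}(\mathcal E+\lambda^{6-2N}).
\]
Gronwall's inequality gives $\mathcal E\lesssim\lambda^{6-2N}$ for $r\geq1$.

Let $\eta(r)$ be a cutoff equal to $1$ for $r\leq1$ and to $0$ for $r\geq2$. Define
\[
e_n=\eta H+(1-\eta)R^{-1}b^{-(d-1)/2}v
\]
for $r\leq L$, and extend it oddly. The estimates above give $\|e_n\|_{L^2}\lesssim\log\lambda$ and $\|(P-\tau_n^2)e_n\|_{L^2}\lesssim\lambda^{3-N}$. With (\ref{count}), we have a resonant family.

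\textbf{Step 5: Focusing.} Choose a Schwartz function $\psi_0$ whose $L^1$ and $L^2$ norms are at most $1$. We require that $\widehat{\psi_0}$ be nonnegative, compactly supported in the cone over $\{y\in J_0\}$, and not identically zero on $\Sp^{d-1}$. Put
\[
\psi(x)=\lambda^d\psi_0(\lambda(x-\delta\omega_*))\mathbf 1_{|x|\leq1}.
\]
Then $\|\psi\|_{L^{q'}}\leq\lambda^{d/q}$. Since $\tau\delta\,\omega_*\cdot\omega=h^{-1}\cos y$,
\[
\langle e_n,\psi\rangle=\frac12\Big(\frac\tau{2\pi}\Big)^{(d-1)/2}\int_{\Sp^{d-1}}e^{ih^{-1}\cos y}\,\widehat{\psi_0}(\tau\omega/\lambda)F(\omega)\,d\omega+O(\lambda^{-\infty}).
\]
On $J_0$ we have $\sqrt{W_A}=\sin y$, so $S_0+\cos y$ is constant there. Write the cosine in (\ref{Ywkb}) as a sum of two exponentials. One of them cancels the oscillation of $e^{ih^{-1}\cos y}$. The other has a nonstationary phase and contributes $o(1)$. As $\tau/\lambda\to1$, the modulus of the integral tends to
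\[
\frac12\int_{\Sp^{d-1}}\widehat{\psi_0}\,\alpha_0W^{-1/4}\,d\omega>0,
\]
uniformly in $n$. So the family is of point type.
\end{proof}

\subsection{Construction of the metric}
\begin{proof}[Proof of Theorem \ref{thm opt}]
Choose disjoint compact intervals $J^D\subset(1/4,1/2)$, $D\geq2$. Apply Proposition \ref{prop packet} to each pair $(D,J^D)$, with $\|\rho_D\|_{C^D}\leq2^{-D}$. The metric $(1+\sum_D\rho_D)(dy^2+d\omega^2)$ on the cylinder is smooth. It has families of packet type of all orders, because the supports are disjoint.

In arclength, this metric has the form $dr^2+b(r)^2d\omega^2$ on an interval of length less than $2$. Place this interval inside $(7,10)$, and extend $b$ so that (\ref{b}) holds. This defines a metric $g_0$ on the sphere.

Now apply Proposition \ref{prop point} to $g_0$ and each pair $(D,J^D)$, obtaining functions $\tilde\rho_D$ with $\|\tilde\rho_D\|_{C^D}\leq2^{-D}$. The metric $g=(1+\sum_D\tilde\rho_D)g_0$ is smooth. Each $\tilde\rho_D$ vanishes near the supports of all the families other than its own. Thus $g$ has resonant families of both types and of all orders.

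All these quasimodes vanish on a fixed small ball, centered at a point with $r=11/2$ and $y=\pi/2$. The complement of a smaller concentric ball is a closed disc. Embed this disc in $M$ or in $\R^d$, and extend the metric smoothly. In the second case, take it Euclidean near infinity. The families are unchanged, and Proposition \ref{prop red} completes the proof.
\end{proof}

\section{Nonlinear applications}
\begin{proof}[Proof of Corollary \ref{coro}]
We test the first nonlinear Picard iterate, as in \cite{BGT2}. Let $u_0\in C^\infty(M)$ and $v(t)=e^{it\Lambda_g^\sigma}u_0$. For small real $a$, iteration in $H^k$, $k>d/2$, gives a smooth solution on $[0,T]$ with data $au_0$. In each of these spaces,
\[
u(T)=av(T)+i\mu a^\nu\int_0^Te^{i(T-t)\Lambda_g^\sigma}(|v|^{\nu-1}v)(t)\,dt+O(|a|^{2\nu-1}).
\]
If a $C^\nu$ map as in the statement existed, its $\nu$-th derivative at $0$ would be a bounded multilinear map. Hence
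\[
\Big\|\int_0^Te^{-it\Lambda_g^\sigma}(|v|^{\nu-1}v)(t)\,dt\Big\|_{H^\gamma}\lesssim\|u_0\|_{H^\gamma}^\nu .
\]
Pairing with $u_0$ gives
\[
\|v\|_{L^{\nu+1}([0,T]\times M)}^{\nu+1}\lesssim\|u_0\|_{H^\gamma}^\nu\|u_0\|_{H^{-\gamma}}.
\]
Take $u_0$ from (\ref{lower}) with $p=q=\nu+1$, and let $D\to\infty$. We obtain
\[
(\nu-1)\gamma\geq(\nu+1)s_{pq}\geq\frac{(\nu-1)d}2-1,
\]
which contradicts the assumption on $\gamma$.
\end{proof}

\end{document}
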